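\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,hscale=0.8,vscale=0.82]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\BGam}{B\overline{\Gamma}{}^{r}_{q}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem*{nntheorem}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
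\newtheorem{corollary}[definition]{Corollary}

\begin{document}

\title{Abstract and Topological Cohomology of Diffeomorphism Groups:\\
The Haefliger--Thurston Conjecture Fails in Finite Differentiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for every integer $2\le r<\infty$ and every manifold of dimension $q\ge 2$, the abstract and the topological cohomology of the group of compactly supported $C^r$-diffeomorphisms differ in some degree at most $q$. More precisely, the rational homology of the abstract group has the dimension of the continuum in degree $\max(2,\lceil q/(r-1)\rceil)$. Hence Haefliger's classifying space for framed $C^r$-foliations of codimension $q$ is not $2q$-connected. This disproves the Haefliger--Thurston conjecture for all these $r$ and $q$. Applications include the exact connectivity of this space for large $r$, central extensions without a locally continuous cocycle, and a continuum of non-cobordant foliations by surfaces.
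\end{abstract}

\begin{tabular}{rp{35em}}
\textbf{MSC:} & 57R32 (primary), 22E41, 57S05, 20J06 (secondary)\\
\textbf{Keywords:} & cohomology for topological groups, diffeomorphism group, Haefliger's classifying space, central extension, foliated cobordism
\end{tabular}

\section*{Introduction}

A topological group $G$ has a cohomology that takes the topology into account and one that ignores it. The first has many definitions. Wagemann and Wockel \cite{WW} showed that, under mild assumptions, they all agree with the cohomology of the cochains that are continuous near the identity. These cochains form a subcomplex of the complex of all cochains, so the remaining comparison problem takes a concrete form: which abstract cocycles are cohomologous to locally continuous ones? For discrete coefficients this asks how far the map
\[
 BG^{\delta}\to BG
\]
is from being a homology equivalence, where $G^\delta$ is $G$ with the discrete topology. The question was studied by Milnor for Lie groups \cite{Mil83}, and by Mather and Thurston for groups of diffeomorphisms.

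Let $G$ be the group of compactly supported $C^r$-diffeomorphisms of a manifold of dimension $q$. The above map is a homology equivalence for $r=0$ \cite{Mat71,Thu74a} and for $r=1$ \cite{Tsu89}. For $r\ge2$ the Godbillon--Vey class obstructs this in degree $q+1$, but no secondary characteristic class lives in a lower degree. The \emph{Haefliger--Thurston conjecture} \cite{Thu74a,Hae79} asserts that the map is a homology isomorphism up to degree $q$ and is onto in degree $q+1$. Equivalently, Haefliger's space $\BGam$ should be $2q$-connected. See \cite[Sect.~1]{Nar22} or \cite[Conj.~2.1]{Nar24} for the statement in class $C^r$.

Several results support the conjecture. It holds in degree one for $r\neq q+1$ \cite{Thu74a,Mat74}. It holds in degrees up to roughly $q/(r+1)$ \cite{Tsu85}. Its analogue for continuous cochains on groups of smooth diffeomorphisms holds in the whole range \cite{Hae79}, \cite[Cor.~1.3]{Nar26}. We prove that it is nevertheless false for all integers $r\ge2$ and $q\ge2$. Our method needs $r$ to be finite and says nothing about $r=\infty$.

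The argument follows the pattern of Mumford's theorem on zero-cycles \cite{Mum68}. If all cycles in a large family bound, then many of them bound in the same combinatorial way, and this forces a differential form on the family to vanish. Our form is a cup product of infinitesimal deformations, as in Goldman's work \cite{Gol84}. Its factors are variations of the logarithm of the Jacobian, the function that also enters the Bott--Thurston cocycle \cite{Bot77}. The new point is that we sum the product over a single orbit instead of integrating it over the manifold. No $q$-form is then needed, and the degree can be as low as two. The work lies in making the sum converge, and in differentiating null-homologies that need not even depend continuously on the cycle.

The first section recalls the comparison map and the results on it that we use. The second contains the algebraic obstruction, which concerns cocycles on an orbit that decay at infinity. In the third we construct finite families of diffeomorphisms out of many small bumps with independent signs. In the fourth we show that uniformly bounded null-homologies for these families would produce the forbidden cocycles. A category argument then gives the main result in Section~\ref{sect:main}.

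\begin{nntheorem}
Let $M$ be a connected manifold of dimension $q\ge2$, let $r\ge2$ be an integer, and put
\[
 k_0=\max\bigl(2,\lceil q/(r-1)\rceil\bigr)\le q .
\]
Then $H_{k_0}(\Diff^r_c(M)^\delta;\Q)$ has the dimension of the continuum, while $H_{k_0}(B\Diff^r_c(M);\Q)$ is countable. In particular, $\BGam$ is not $(q+k_0)$-connected, and hence not $2q$-connected.
\end{nntheorem}

Section~\ref{sect:applications} draws the consequences for Haefliger's space, for locally continuous cohomology and for foliations. The last section can be read on its own and supplies two analytic estimates.

\section*{Conventions}

Throughout, $M$ is a connected, second countable smooth manifold without boundary, of dimension $q\ge2$. We fix an integer $r\ge2$ and put $s=r-1$. We write $G=\Diff^r_c(M)$, and $G_0$ for the subgroup of elements that are isotopic to the identity with compact support. The cardinality of the continuum is $\fc$.

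We identify an open subset of $M$ with $\R^q$, choose a Riemannian metric on $M$ that is Euclidean on $[-3,3]^q$, and put $Q=(0,1)^q$. For $g\in G$ let $\ell(g)=\log|\det Dg|$. This is a compactly supported function of class $C^s$, and
\begin{equation}\label{eq:chain}
 \ell(gh)=\ell(g)\circ h+\ell(h).
\end{equation}
A subset of $G$ is \emph{bounded} if its elements are supported in a common compact set and if they and their inverses are bounded in $C^r$. Products of bounded sets are bounded, and $G$ is a countable union of bounded sets. On a bounded set, $\ell$ is bounded in $C^s$.

The homological degree $k$ is chosen according to one of two cases.
\begin{description}
 \item[Case I:] $2s\le q$, and $k$ is any integer with $k\ge q/s$.
 \item[Case II:] $2s>q$, and $k=2$.
\end{description}
Thus $k=k_0$ is always allowed, and $s\ge2$ in Case~II. Group homology is computed from the normalized bar complex, with simplices $[g_1|\dots|g_k]$. We write $[a,b]=aba^{-1}b^{-1}$.

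\section{Locally continuous and abstract cohomology}

This section fixes the comparison map and lists the known results on which the applications rest.

\begin{definition}
Let $H$ be a topological group and $A$ a discrete abelian group with trivial action. The cochains $H^n\to A$ that are continuous near the identity form a complex, whose cohomology is denoted by $H^n_{\mathrm{loc},c}(H,A)$. Forgetting the continuity condition gives the \emph{comparison map}
\[
 \iota^n\colon H^n_{\mathrm{loc},c}(H,A)\to H^n(H^\delta,A).
\]
\end{definition}

\begin{remark}\label{rem:WW}
If $H$ is metrizable, then $H^n_{\mathrm{loc},c}(H,A)\cong H^n(BH;A)$ by \cite[Sect.~4]{WW}. This applies to $G$ and $G_0$ when $M$ is closed.
\end{remark}

For compact $K\subseteq M$, the group $G_K$ of elements supported in $K$ is a Polish group in the $C^r$-topology. For non-compact $M$ we let $BG$ be the homotopy colimit of the spaces $BG_K$.

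\begin{lemma}\label{lem:countable}
The integral homology groups of $BG$ and $BG_0$ are countable.
\end{lemma}

\begin{proof}
A diffeomorphism close to the identity is joined to it by moving each point along a shortest geodesic, and this does not enlarge the support. So sufficiently close maps $S^n\to G_K$ are homotopic. The space of these maps is separable, hence $\pi_n(G_K)$ is countable. Thus $BG$ and $BG_0$ have countable homotopy groups, and therefore countable homology groups.
\end{proof}

\begin{remark}\label{rem:known}
Let $\BGam$ be the classifying space for Haefliger structures of class $C^r$ and codimension $q$ with framed normal bundle. Let $B\overline G$ be the homotopy fiber of $BG^\delta\to BG$. We use the following results.
\begin{enumerate}
 \item For $M=\R^q$ there is a homology equivalence $B\overline G\to\Omega^q\BGam$. This is the Mather--Thurston Theorem \cite{Thu74a,Mat79}.
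 \item If $r\ne q+1$, then $\Diff^r_c(\R^q)_0$ is perfect and $\BGam$ is $(q+1)$-connected \cite{Mat74}.
\end{enumerate}
Of these, only the perfectness enters the proof of Theorem~\ref{thm:main}, and only in Case~II.
\end{remark}

\section{Cocycles on an orbit}

We now describe the obstruction to being a boundary. It is purely algebraic. Let $\pi$ be a group with a finite symmetric generating set $S$, and let $Y$ be a transitive $\pi$-set with base point $o$. Denote by $|y|$ the least length of a word in $S$ that takes $o$ to $y$.

\begin{definition}
An \emph{orbit cocycle} is a map $w\colon\pi\times Y\to\R$ with
\[
 w(gh,y)=w(g,hy)+w(h,y).
\]
For orbit cocycles $w^1,\dots,w^k$ put
\[
 \sigma(R)=\sum_{j=1}^k\ \sum_{g\in S}\ \sum_{|y|=R}|w^j(g,y)|^k .
\]
We say that they \emph{decay} if $\liminf_{R\to\infty}\bigl(\sigma(R)+\dots+\sigma(R+D)\bigr)=0$ for every $D\ge0$. We also put
\[
 \kappa([g_1|\dots|g_k],y)=\prod_{j=1}^k w^j(g_j,\,g_{j+1}\cdots g_k\,y)
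\]
and extend $\kappa$ linearly to $k$-chains.
\end{definition}

\begin{lemma}\label{lem:flux}
If $w^1,\dots,w^k$ decay and $\zeta\in C_k(\pi)$ is a boundary, then
\[
 \liminf_{R\to\infty}\Bigl|\sum_{|y|\le R}\kappa(\zeta,y)\Bigr|=0 .
\]
\end{lemma}

\begin{proof}
The $w^j$ are $1$-cocycles on the action groupoid of $Y$, and $\kappa$ is their cup product. For $c=[g_0|\dots|g_k]$ and $c'=[g_0|\dots|g_{k-1}]$, the cocycle identity for $\kappa$ reads
\[
 \kappa(\partial c,y)=(-1)^{k+1}\bigl(\kappa(c',y)-\kappa(c',g_ky)\bigr).
\]
When we sum over $|y|\le R$, all terms cancel except some $\pm\kappa(c',y)$ for which $|y|-R$ is bounded. Each factor of such a term is a sum of boundedly many values $w^j(g,y')$ with $g\in S$ and $y'$ at bounded distance from $y$. By the inequality of arithmetic and geometric means, there are constants $C$ and $D$, depending on a chain with boundary $\zeta$, such that
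\[
 \Bigl|\sum_{|y|\le R}\kappa(\zeta,y)\Bigr|\le C\bigl(\sigma(R-D)+\dots+\sigma(R+D)\bigr). \qedhere
\]
\end{proof}

\begin{definition}
Let $\alpha_1,\dots,\alpha_k$ and $\beta_1,\dots,\beta_b$ be elements of a group. Let $F$ be the free group on the symbols $\alpha_1,\dots,\alpha_k$, and let $e_j\colon F\to\Z$ be the exponent sum of $\alpha_j$. A $k$-chain is \emph{marked} if it is the sum of
\begin{enumerate}
 \item the image of a chain $\zeta'\in C_k(F)$ with $\langle e_1\cup\dots\cup e_k,\zeta'\rangle\ne0$, and
 \item a chain in the subgroup generated by $\beta_1,\dots,\beta_b$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex:marked}
If the $\alpha_l$ commute, then $\sum_{\vartheta\in\mathfrak S_k}\sgn(\vartheta)[\alpha_{\vartheta(1)}|\dots|\alpha_{\vartheta(k)}]$ is a marked cycle.

Now let $k=2$, and suppose that $c=[\alpha_1,\alpha_2]$ lies in the commutator subgroup of $\langle\beta_1,\dots,\beta_b\rangle$. The chain
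\[
 \zeta'=[\alpha_1|\alpha_2]-[\alpha_2|\alpha_1]-[c\,|\,\alpha_2\alpha_1]
\]
has boundary $-[c]$ and pairs to $1$ with $e_1\cup e_2$. Adding a chain in $\langle\beta_1,\dots,\beta_b\rangle$ with boundary $[c]$ gives a marked cycle.
\end{example}

\begin{proposition}\label{prop:obstruction}
Let $\alpha_l,\beta_\nu\in\pi$. Suppose that there are decaying orbit cocycles $w^1,\dots,w^k$ and a function $f\colon Y\to\R$ such that
\begin{enumerate}
 \item $w^j(\alpha_l,\cdot)=\delta_{jl}f$ and $w^j(\beta_\nu,\cdot)=0$ for all $j,l,\nu$;
 \item each $\alpha_l$ fixes each point at which $f$ does not vanish;
 \item $f^k\ge0$ and $f(o)\ne0$.
\end{enumerate}
Then no marked chain is a boundary.
\end{proposition}

\begin{proof}
The $w^j$ vanish on the subgroup generated by the $\beta_\nu$. The function $f$ is invariant under $F$, so $w^j(g,\cdot)=e_j(g)f$ for $g\in F$. For a marked chain $\zeta$ we get
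\[
 \kappa(\zeta,y)=\langle e_1\cup\dots\cup e_k,\zeta'\rangle\,f(y)^k .
\]
The sums in Lemma~\ref{lem:flux} are therefore bounded away from zero.
\end{proof}

\section{Test families}

In this section we construct the diffeomorphisms whose cycles will fail to bound. They consist of bumps of $m$ different sizes, each carrying an independent sign. We need many sizes because a given diffeomorphism may move the bumps of one size by about their own diameter. Lemma~\ref{lem:returns} shows that it cannot do so for more than a small fraction of all bumps.

Fix a smooth vector field $X$ with compact support in $Q$ and points $\xi,\xi'\in Q$ with $\dv X(\xi)=1$ and $\dv X(\xi')=0$. Put $c_X=\sup|D^rX|$, using the Euclidean norm on tensors.

\begin{definition}
Let $Q_0\subset Q$ be a closed cube with rational vertices and sides parallel to the axes. Let $\varepsilon>0$ be rational, and let $m\ge2$ and $N\ge1$ be integers. Divide $Q_0$ into $N^q$ equal cubes, called \emph{blocks}. Let $\lambda_0$ be their side length, and put $\lambda_n=m^{-3n}\lambda_0$.

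For $1\le n\le m$, divide each block into cubes of side $\lambda_n$. In Case~II all of these cubes are called \emph{cells of level $n$}. In Case~I we cut each block into $m$ equal parallel slabs, and only the cubes in the $n$-th slab are cells of level $n$. Let $I_n$ be the set of cells of level $n$, and let $I=I_1\cup\dots\cup I_m$.

For a cell $i=b_i+\lambda(i)\overline Q$ we define
\[
 X_i(x)=\lambda(i)^r\,X\Bigl(\frac{x-b_i}{\lambda(i)}\Bigr),\qquad
 x_i=b_i+\lambda(i)\xi,\qquad x_i'=b_i+\lambda(i)\xi'.
\]
Put $\tau=\varepsilon$ in Case~I and $\tau=\varepsilon/\sqrt m$ in Case~II. In both cases
\begin{equation}\label{eq:mu}
 \mu(i)=\frac{\tau^2\lambda(i)^q}{\varepsilon^2\vol Q_0}
\end{equation}
is a probability measure on $I$.

Let $\Omega=\{\pm1\}^{I\times\{1,\dots,k\}}$, with the uniform measure and expectation $\E$. For $\omega\in\Omega$ and $1\le l\le k$ put
\[
 A_l(\omega)=\tau\sum_{i\in I}\chi_i(\omega)\,\omega_{il}\,X_i,
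\]
and let $a_l(\omega)$ be the time-one map of this vector field. In Case~I we take $\chi_i=1$. In Case~II we define $\chi_i\in\{0,1\}$ by induction on the level: for $i\in I_n$ we put $\chi_i=1$ exactly if
\begin{equation}\label{eq:stop}
 \Bigl|\sum_{i'\in I_1\cup\dots\cup I_{n-1}}\chi_{i'}\,\omega_{i'l}\,D^rX_{i'}(x_i)\Bigr|\le 2c_X\sqrt m
 \qquad\text{for } l=1,2 .
\end{equation}
\end{definition}

Note that the restriction of $A_l(\omega)$ to a block depends only on the signs of the cells in that block.

\begin{lemma}\label{lem:family}
The test families have the following properties.
\begin{enumerate}
 \item $\|A_l(\omega)\|_{C^r}\le C\varepsilon$, where $C$ depends only on $X$, $q$ and $r$.
 \item $\E[\omega_{ij}A_l]=\delta_{jl}\,\tau p_iX_i$, where $p_i=\E[\chi_i]\ge\frac12$.
 \item Fix $Q_0$, $\varepsilon$ and $m$, and let $N\to\infty$. Uniformly in $\omega$, the map $a_l$ moves points by $O(N^{-r})$, we have $a_l-\id-A_l\to0$ in $C^r$, and $\ell(a_l)-\dv A_l\to0$ in $C^s$.
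 \item In Case~I the $a_l$ commute. In Case~II, $[a_1,a_2]\to\id$ in $C^{r+1}$ in the limit just described.
\end{enumerate}
\end{lemma}

\begin{proof}
In Case~I the $X_i$ have disjoint supports, which gives the first two claims and the commutativity.

Consider Case~II and a point $x$. Among the cells with $\chi_i=1$ that contain $x$ in their interior, let $i$ have the highest level $n$. (If there is none, then $D^rA_l(x)=0$.) The terms of higher level vanish at $x$, and the term of level $n$ contributes at most $\tau c_X$ to $|D^rA_l(x)|$. The sum in \eqref{eq:stop} varies over $i$ by at most $C\sum_{n'<n}\lambda_n/\lambda_{n'}\le C$. Thus $|D^rA_l(x)|\le\tau(2c_X\sqrt m+C)\le C\varepsilon$. Since $A_l$ is supported in $Q$, this bounds the whole $C^r$-norm.

As $\chi_i$ depends only on signs of lower level, the random variables $\chi_i\omega_{il}$ are pairwise orthogonal. For the same reason, $\E[\omega_{ij}\chi_{i'}\omega_{i'l}]$ is $p_i$ if $(i,j)=(i',l)$ and zero otherwise. At most one cell of each level contributes to the sum in \eqref{eq:stop}, so its second moment is at most $mc_X^2$. By Chebyshev's inequality, $1-p_i\le2\cdot\frac14$.

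For the remaining claims, rescale a block to the unit cube. Then $A_l$ becomes $\lambda_0^s\bar A$, where $\bar A$ belongs to a finite set of smooth vector fields that does not depend on $N$. In these coordinates $a_l-\id$ is $O(\lambda_0^s)$, while
\[
 a_l-\id-A_l,\qquad [a_1,a_2]-\id,\qquad \ell(a_l)-\dv A_l
\]
are $O(\lambda_0^{2s})$ in every $C^\nu$-norm. In the original coordinates the first two expressions are $O(\lambda_0^{2s+1-\nu})$ in $C^\nu$, and the third is $O(\lambda_0^{2s-\nu})$. This suffices, since $s\ge1$ always and $s\ge2$ in Case~II.
\end{proof}

\begin{definition}
A diffeomorphism \emph{keeps} the cell $i$ if it moves every point of $i$ by at most $2\lambda(i)/m$. It \emph{displaces} $i$ if it moves some point of $i$ by at least $m\lambda(i)/2$.
\end{definition}

\begin{lemma}\label{lem:returns}
Fix $Q_0$, $m$ and a bounded set $\cB\subseteq G$. For all large $N$ and all $g\in\cB$, the set of cells that $g$ neither keeps nor displaces has $\mu$-measure at most $(4q+1)/m$.
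\end{lemma}

\begin{proof}
We argue in one block $B$, with $\mu$ conditioned on the cells in $B$. Each level then has measure $1/m$. The cells contained in a given subset of $B$ have measure at most the relative volume of that subset.

If $g$ moves all points of $B$ by at least $\lambda_0$, then it displaces every cell. Otherwise $g(B)$ lies within distance $O(\lambda_0)$ of $B$. Since $r\ge2$, the map $g-\id$ differs on $B$ from an affine map $\phi$ by $O(\lambda_0^2)$. For large $N$ this error is at most $\lambda_m/m$.

Put $d=\max_B|\phi|$ and $B'=\{x\in B:|\phi(x)|<d/m\}$. If $B'$ is not empty, then the component of $\phi$ in a suitable direction varies by at least $d/2$ over $B$. One of its partial derivatives then has absolute value at least $d/(2q\lambda_0)$. So $B'$ has relative volume at most $4q/m$.

If $d\le\lambda_n/m$, then $g$ keeps all cells of level $n$. If $d\ge m^2\lambda_n$, then $g$ displaces all cells of level $n$ that are not contained in $B'$. At most one level satisfies neither inequality.
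\end{proof}

\section{Linearization of null-homologies}

The point of this section is that the test families cannot be extended, with uniform bounds, to a group in which a marked chain is a boundary. No continuity of the extensions is assumed. In place of derivatives we use their correlations with the individual signs.

\begin{proposition}\label{prop:key}
Let $\pi$ be a finitely generated group with elements $\alpha_l,\beta_\nu$ for which some marked chain is a boundary. Let $S$ be a finite symmetric generating set containing these elements. Fix $Q_0$, $\varepsilon$, a bounded set $\cB\subseteq G$, elements $g_1,\dots,g_k\in G$ with supports disjoint from $Q_0$, and elements $h_1,\dots,h_b\in G$.

Then there is no system of homomorphisms $\rho_\omega\colon\pi\to G$, given for all $m\ge2$, all $N\ge N_0(m)$ and all $\omega\in\Omega$, with the following properties.
\begin{enumerate}
 \item[(a)] $\rho_\omega(S)\subseteq\cB$.
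 \item[(b)] The $C^0$-distance between $\rho_\omega(\alpha_l)$ and $a_l(\omega)g_l$ is at most $N^{-r}$.
 \item[(c)] For fixed $m$ and $N\to\infty$, the functions $\ell(\rho_\omega(\alpha_l))-\ell(a_l(\omega)g_l)$ and $\ell(\rho_\omega(\beta_\nu))-\ell(h_\nu)$ tend to zero in $C^s$, uniformly in $\omega$.
\end{enumerate}
\end{proposition}

For the rest of the section we suppose that such a system exists. Constants $C$ may depend on the fixed data, but not on $m$ or $N$.

Let $K\subseteq M$ be a compact set containing $\overline Q$ and the supports of all elements of $\cB$. Choose finitely many charts $\psi_a$ whose images in $\R^q$ are bounded and have disjoint closures. Choose smooth functions $\theta_a$, compactly supported in the domains of the $\psi_a$, such that the interiors of the sets $\{\theta_a=1\}$ cover $K$. For $u\in C^s(M)$ put
\[
 u^\sharp=\sum_a(\theta_au)\circ\psi_a^{-1}\in C^s_c(\R^q),\qquad \|u\|=\|D^su^\sharp\|_{L^2}.
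\]
We identify each cell with a basis vector of the Euclidean space $\R^I$. For $t\in\R^I$ we put $\varphi_t=\tau\sum_it_ip_i\dv X_i$.

\begin{lemma}\label{lem:response}
For fixed $m$ and large $N$ there are a homomorphism $\rho$ among the $\rho_\omega$ and functions $u^j_t(g)\in C^s(M)$, for $1\le j\le k$ and $g\in\pi$, which depend linearly on $t\in\R^I$ and have the following properties.
\begin{enumerate}
 \item For $|t|\le1$ and $g,h\in\pi$,
 \[
  \bigl|u^j_t(gh)-u^j_t(g)\circ\rho(h)-u^j_t(h)\bigr|\le C_{g,h}\,N^{-s-1/2}.
 \]
 \item For $|t|\le1$ and $g\in S$ we have $|D^su^j_t(g)^\sharp|\le C$.
 \item The quadratic form $\mathcal E(t)=\sum_j\sum_{g\in S}\|u^j_t(g)\|^2$ has trace at most $C$.
 \item The trace of the quadratic form
 \[
  \mathcal D(t)=\sum_{j,l}\|u^j_t(\alpha_l)-\delta_{jl}\varphi_t\|^2+\sum_{j,\nu}\|u^j_t(\beta_\nu)\|^2
 \]
 tends to zero as $N\to\infty$.
\end{enumerate}
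\end{lemma}

\begin{proof}
Put $\eta=N^{-s-1/2}=N^{-r+1/2}$. By Lemma~\ref{lem:entropy}, $\cB$ is covered by $\exp(o(N^q))$ sets of $C^0$-diameter at most $\eta$. So there is a subset $\Omega'\subseteq\Omega$ of measure $\exp(-o(N^q))$ on which each $\rho_\omega(g)$ with $g\in S$ stays in one of these sets. Let $\rho$ be one of the $\rho_\omega$ with $\omega\in\Omega'$. By (a), the $C^0$-distance between $\rho_\omega(h)$ and $\rho(h)$ is at most $C_h\eta$ for all $\omega\in\Omega'$ and $h\in\pi$.

For $\omega\in\Omega$, let $\omega^*$ be a nearest point of $\Omega'$ for the Hamming distance $d_H$. The bounded differences inequality \cite{McD89}, applied to the distance from $\Omega'$, shows that $\Omega'$ has measure at most
\[
 \exp\bigl(-2\,\E[d_H(\omega,\omega^*)]^2/(k|I|)\bigr).
\]
For fixed $m$ the number $|I|$ is a constant multiple of $N^q$. Hence
\begin{equation}\label{eq:hamming}
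 \E[d_H(\omega,\omega^*)]=o(N^q).
\end{equation}
We define
\[
 u^j_t(g)=\E\Bigl[\Bigl(\sum_it_i\omega_{ij}\Bigr)\,\ell\bigl(\rho_{\omega^*}(g)\bigr)\Bigr].
\]

The first factor has $L^2(\Omega)$-norm $|t|$, which gives the second claim. The functions $\ell(\rho_{\omega^*}(g))$ are uniformly Lipschitz because $s\ge1$. So replacing $\rho_{\omega^*}(h)$ by $\rho(h)$ in the composition in \eqref{eq:chain} causes an error of at most $C_{g,h}\eta$. This gives the first claim. The signs $\omega_{ij}$ are orthonormal in $L^2(\Omega)$, so Bessel's inequality gives the third:
\[
 \tr\mathcal E\le\sum_{g\in S}\E\,\|\ell(\rho_{\omega^*}(g))\|^2\le C .
\]

For the last claim put
\[
 \Theta_l(\omega)=\ell(\rho_{\omega^*}(\alpha_l))-\ell(g_l)-\dv A_l(\omega).
\]
By Lemma~\ref{lem:family} we have $\E[\omega_{ij}\Theta_l]=u^j_i(\alpha_l)-\delta_{jl}\varphi_i$. Since $a_l$ and $g_l$ have disjoint supports, $\ell(a_lg_l)=\ell(a_l)+\ell(g_l)$. By (c) and Lemma~\ref{lem:family}, $\Theta_l(\omega)$ therefore differs by $o(1)$ in $C^s$ from $\dv(A_l(\omega^*)-A_l(\omega))$. The latter function is bounded in $C^s$ and is supported in at most $d_H(\omega,\omega^*)$ blocks. So $\E\|\Theta_l\|^2\to0$ by \eqref{eq:hamming}, and Bessel's inequality applies again. The terms with $\beta_\nu$ are treated in the same way, using $\ell(\rho_{\omega^*}(\beta_\nu))-\ell(h_\nu)$.
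\end{proof}

We next choose one good cell for each $m$ and magn	ify it to unit size. Call a sequence of functions $v$ in $C^s_c(\R^q)$ \emph{admissible} if $\|D^sv\|_{L^2}$ is bounded along it and, in addition, $\|D^sv\|_{L^\infty}$ is bounded in Case~I, or $\|v\|_{L^2}$ is bounded in Case~II.

\begin{lemma}\label{lem:cell}
For each large $m$ one can choose $N$, a homomorphism $\rho$ among the $\rho_\omega$, a cell $i$, and functions $\Phi$ and $v^j(g)$ in $C^s(M)$, for $1\le j\le k$ and $g\in\pi$, as follows. Write $\lambda=\lambda(i)$ and $\tilde v(z)=v^\sharp(\lambda z)$. Then, as $m\to\infty$:
\begin{enumerate}
 \item $v^j(gh)-v^j(g)\circ\rho(h)-v^j(h)\to0$ uniformly on $M$, for all $g,h\in\pi$.
 \item The sequences $\tilde\Phi$ and $\tilde v^j(g)$, for $g\in S$, are admissible.
 \item $D^s\bigl(\tilde v^j(\alpha_l)-\delta_{jl}\tilde\Phi\bigr)$ and $D^s\tilde v^j(\beta_\nu)$ tend to zero in $L^2$.
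 \item $\Phi(x_i)-\Phi(x_i')\ge\frac14$. The support of $\Phi$ lies in $Q_0$, and in Case~I it lies in $i$.
 \item For each $g\in\pi$ and all large $m$, the map $\rho(g)$ keeps or displaces $i$.
 \item Each $\rho(\alpha_l)$ moves the points of $Q_0$ by $o(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $\pi$. Given $m$, choose $N$ so large that Lemma~\ref{lem:returns} applies to $\rho(g)$ for the first $\lfloor\sqrt m\rfloor$ elements $g$, and that
\[
 \tau^{-1}\lambda_m^{-s}N^{-s-1/2}\le1/m,\qquad \tr\mathcal D\le1/m .
\]
By (b) and Lemma~\ref{lem:family}, we may also require that $\rho(\alpha_l)$ moves the points of $Q_0$ by at most $\lambda_m/m$. This gives the last claim.

We attach to each cell a vector $t(i)\in\R^I$ with $|t(i)|\le1$. In Case~I we take $t(i)=i$.

In Case~II we first remove the low frequencies. Let $T$ be a large constant, and tile $\R^q$ by cubes of side $T\lambda_n$. Let $V_n\subseteq\R^{I_n}$ consist of those $t$ for which every $u^j_t(g)^\sharp$ with $g\in S$ is orthogonal, on each of these cubes, to the polynomials of degree less than $s$. At most $C(T\lambda_n)^{-q}$ cubes meet the images of the charts, whereas $|I_n|=\lambda_n^{-q}\vol Q_0$. So we can choose $T$, independently of $m$ and $N$, such that $V_n$ has codimension at most $|I_n|/20$. For $i\in I_n$ let $t(i)$ be the orthogonal projection of $i$ to $V_n$. The numbers $1-t(i)_i$ are non-negative and add up to the codimension. Hence $t(i)_i\ge\frac12$ outside a set of $\mu$-measure at most $\frac1{10}$. Poincar\'e's inequality on each cube gives
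\begin{equation}\label{eq:poincare}
 \|u^j_{t(i)}(g)^\sharp\|_{L^2}\le C\lambda(i)^s\,\|u^j_{t(i)}(g)\|\qquad\text{for } g\in S.
\end{equation}

In both cases $\sum_i\mathcal E(t(i))\le\tr\mathcal E$ and $\sum_i\mathcal D(t(i))\le\tr\mathcal D$. By Markov's inequality, each of the estimates
\begin{equation}\label{eq:markov}
 \mathcal E(t(i))\le10\,\mu(i)\tr\mathcal E,\qquad \mathcal D(t(i))\le10\,\mu(i)\tr\mathcal D
\end{equation}
holds outside a set of measure at most $\frac1{10}$. The exceptional sets of Lemma~\ref{lem:returns} for the first $\lfloor\sqrt m\rfloor$ elements have total measure $O(m^{-1/2})$. For large $m$ we can thus choose a cell $i$ outside all these sets. This gives the fifth claim. We put
\[
 v^j(g)=\tau^{-1}\lambda^{-s}\,u^j_{t(i)}(g),\qquad \Phi=\tau^{-1}\lambda^{-s}\,\varphi_{t(i)} .
\]

The first claim follows from Lemma~\ref{lem:response} and the choice of $N$. The fourth holds since $\Phi(x_i)-\Phi(x_i')=t(i)_i\,p_i$. If $v=\tau^{-1}\lambda^{-s}u$, then by \eqref{eq:mu}
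\[
 \|D^s\tilde v\|_{L^2}^2=\tau^{-2}\lambda^{-q}\|u\|^2=\frac{\|u\|^2}{\mu(i)\,\varepsilon^2\vol Q_0}.
\]
So \eqref{eq:markov} gives the third claim, and it bounds $D^s\tilde v^j(g)$ and $D^s\tilde\Phi$ in $L^2$.

It remains to check the additional condition for admissibility. In Case~I the constant $\tau=\varepsilon$ is fixed, so the $s$-th derivatives are uniformly bounded, by Lemma~\ref{lem:response} and by the definition of $X_i$. In Case~II, \eqref{eq:poincare} bounds $\tilde v^j(g)$ in $L^2$. Also $\|\tilde\Phi\|_{L^2}\le C|t(i)|$, because the $X_{i'}$ of one level have disjoint supports.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We let $m\to\infty$ in Lemma~\ref{lem:cell} and construct the data of Proposition~\ref{prop:obstruction}. We pass to subsequences freely; only countably many conditions occur, so a diagonal argument applies. The dependence of $\rho$, $i$ and $\lambda$ on $m$ is suppressed.

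\emph{The orbit.} For fixed $g\in\pi$, the maps $\rho(g)$ are uniformly bi-Lipschitz. We may therefore assume that $\rho(g)$ either moves all points of $i$ by $o(\lambda)$, or moves all of them by distances whose ratio to $\lambda$ tends to infinity. The elements of the first kind form a subgroup $\pi'$. We put $Y=\pi/\pi'$ and let $o$ be the trivial coset.

For each $y\in Y$ choose a representative $\gamma$ of length $|y|$. We may assume that $\rho(\gamma)x_i$ converges in $K$. Choose a chart $\psi_a$ with $\theta_a=1$ near the limit, and put
\[
 z_y=\lambda^{-1}\psi_a(\rho(\gamma)x_i),\qquad z_y'=\lambda^{-1}\psi_a(\rho(\gamma)x_i').
\]
There is a constant $L\ge2$, independent of $y$, such that $|z_y-z_y'|\le L^{|y|+1}$ for large $m$. Another representative of $y$ changes these two points by $o(1)$. If $y_1\ne y_2$, then $|z_{y_1}-z_{y_2}|\to\infty$.

\emph{The cocycles.} For $y=\gamma\pi'$ we define
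\begin{align*}
 w^j(g,y)&=\lim_{m\to\infty}\Bigl(v^j(g)(\rho(\gamma)x_i)-v^j(g)(\rho(\gamma)x_i')\Bigr),\\
 f(y)&=\lim_{m\to\infty}\Bigl(\Phi(\rho(\gamma)x_i)-\Phi(\rho(\gamma)x_i')\Bigr).
\end{align*}
For $\Phi$ and for $g\in S$, Lemma~\ref{lem:twopoint} shows that these differences are bounded, and that their limits along a subsequence do not depend on the representative $\gamma$. The first claim of Lemma~\ref{lem:cell} extends this to all $g\in\pi$ and shows that each $w^j$ is an orbit cocycle.

\emph{The conditions on $f$.} The third claim of Lemma~\ref{lem:cell} and the last part of Lemma~\ref{lem:twopoint} give $w^j(\alpha_l,\cdot)=\delta_{jl}f$ and $w^j(\beta_\nu,\cdot)=0$. We have $f(o)\ge\frac14$. In Case~I the function $f$ vanishes away from $o$, and in Case~II we have $k=2$. So $f^k\ge0$ in both cases.

Suppose that $f(y)\ne0$, where $y=\gamma\pi'$. For large $m$, one of the points $\rho(\gamma)x_i$ and $\rho(\gamma)x_i'$ lies in $Q_0$ and is thus moved by $o(\lambda)$ under $\rho(\alpha_l)$. Hence $\gamma^{-1}\alpha_l\gamma\in\pi'$, which means $\alpha_ly=y$.

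\emph{Decay.} Fix $j$ and $g\in S$, and write $w(y)=w^j(g,y)$. Let $E(y)$ be the local energy of the sequence $\tilde v^j(g)$ at $z_y$, as defined in \eqref{eq:energy}. We may assume that the upper limits in that definition are limits for integer radii. Balls of a fixed radius around finitely many distinct $z_y$ are eventually disjoint. Hence
\[
 \sum_{y\in Y}E(y)<\infty .
\]
If $2s>q$, then Lemma~\ref{lem:twopoint} gives $|w(y)|^2\le CE(y)$. If $2s<q$, it gives $|w(y)|^k\le CE(y)^{ks/q}\le CE(y)$. In both situations $\sum_R\sigma(R)$ is finite, so the cocycles decay.

Finally let $2s=q$. We apply Lemma~\ref{lem:twopoint} with $d=L^{|y|+1}$ and $\varrho=(2|S|)^{-|y|}$. At most $|S|^R$ points satisfy $|y|=R$, so
\[
 \sum_{|y|=R}|w(y)|^2\le C\Bigl(2^{-R}+(R+1)\sum_{|y|=R}E(y)\Bigr).
\]
Summing over $j$ and $g$, and using $k\ge2$, we obtain $\sigma(R)^{2/k}\le(R+1)\,c_R$ for a summable sequence $c_R\ge0$. For each $D$ the sequence $c_R+\dots+c_{R+D}$ is summable as well. Since $\sum1/R$ diverges, it follows that
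\[
 \liminf_{R\to\infty}\,(R+D+1)(c_R+\dots+c_{R+D})=0 .
\]
So the cocycles decay in this situation too.

By Proposition~\ref{prop:obstruction}, no marked chain of $\pi$ is a boundary. This contradicts the assumption on $\pi$.
\end{proof}

\section{The main theorem via Baire category}\label{sect:main}

We now build a Polish space of cycles that contains a test family near each point of a dense subset. Proposition~\ref{prop:key} will then say that the null-homologous cycles form a meager set.

Let $\Lambda$ be the countable group generated by the diffeomorphisms $a_l(\omega)$ of all test families. Its elements are smooth and have compact support in the open cube $Q$. So for finitely many of them there is always a cube $Q_0$ disjoint from their supports. Let $G^\nu_\square$ be the identity component of the group of $C^\nu$-diffeomorphisms supported in $[-2,2]^q$. It is a Polish group, and $\Lambda\subseteq G^r_\square\subseteq G_0$.

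\begin{lemma}\label{lem:space}
There are a finitely presented group $\Pi$ with generators $\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_b$, a marked cycle $\zeta\in C_k(\Pi)$, and a non-empty set $Z_0\subseteq\Hom(\Pi,G^r_\square)$ such that the following holds for every $z\in Z_0$.
\begin{enumerate}
 \item The $z(\alpha_l)$ lie in $\Lambda$.
 \item Let $Q_0$ be disjoint from their supports, and fix $\varepsilon$ and $m$. For all large $N$ and all $\omega$ there is $z_\omega\in Z_0$ with $z_\omega(\alpha_l)=a_l(\omega)z(\alpha_l)$. As $N\to\infty$ we have $z_\omega(\beta_\nu)\to z(\beta_\nu)$ in $C^r$, uniformly in $\omega$.
\end{enumerate}
The group $\Pi$ is $\Z^k$ in Case~I and a surface group in Case~II.
\end{lemma}

\begin{proof}
In Case~I take $Z_0=\Hom(\Z^k,\Lambda)$ and the first cycle of Example~\ref{ex:marked}.

In Case~II we have to absorb the commutator $[a_1,a_2]$. Choose $r'\in\{r,r+1\}$ different from $q+1$. Let $H$ be the identity component of the group of $C^{r'}$-diffeomorphisms supported in $\overline Q$. By Remark~\ref{rem:known}, applied to $(-2,2)^q\cong\R^q$, every element of $H$ lies in the image of one of the maps
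\[
 \Psi\colon(G^{r'}_\square)^{2n}\to G^{r'}_\square,\qquad \Psi(h_1,\dots,h_{2n})=[h_1,h_2]\cdots[h_{2n-1},h_{2n}].
\]
These images are analytic sets and thus have the Baire property. So for some $n$ the image is comeager in a non-empty open set $O\subseteq H$. By the Jankov--von Neumann Theorem, $\Psi$ has a Baire measurable section over the part of its image that lies in $O$. This section $\varsigma$ is continuous on a set $O'$ that is comeager in $O$. For these three facts see \cite[21.6, 18.1, 8.38]{Kec95}.

Since $\Lambda$ is countable, the set $\Lambda\cdot(O\setminus O')$ is meager in $H$. Choose $h_0\in O$ outside it. Then $\Lambda h_0\cap O\subseteq O'$. Let
\[
 \Pi=\bigl\langle\alpha_1,\alpha_2,\beta,\beta'\bigm|[\alpha_1,\alpha_2]\,\Psi(\beta)=\Psi(\beta')\bigr\rangle,
\]
where $\beta$ and $\beta'$ are $2n$-tuples of generators. Let $\zeta$ be the second cycle of Example~\ref{ex:marked}. Let $Z_0$ consist of the homomorphisms
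\[
 (\alpha_1,\alpha_2,\beta,\beta')\mapsto\bigl(g_1,\ g_2,\ \varsigma(h_0),\ \varsigma([g_1,g_2]h_0)\bigr),
 \qquad g_1,g_2\in\Lambda,\quad[g_1,g_2]h_0\in O .
\]
If $Q_0$ is disjoint from the supports of $g_1$ and $g_2$, then $[a_1g_1,a_2g_2]=[a_1,a_2][g_1,g_2]$. By Lemma~\ref{lem:family} this tends to $[g_1,g_2]$ in $H$, uniformly in $\omega$. The claim follows since $O$ is open and $\varsigma$ is continuous on $O'$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $k$ be as in Case~I or Case~II. There is a Cantor set of homomorphisms $z\colon\Pi\to G_0$, all supported in one cube, whose classes $z_*[\zeta]$ are linearly independent in $H_k(G^\delta;\Q)$. In particular, $H_k(G^\delta;\Q)$ and $H_k(G_0^\delta;\Q)$ have dimension $\fc$.
\end{theorem}

\begin{proof}
Let $Z$ be the closure of $Z_0$ in $\Hom(\Pi,G^r_\square)$. It is a non-empty Polish space. For non-zero integers $d_1,\dots,d_n$ put
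\[
 \mathcal R=\Bigl\{(z^1,\dots,z^n)\in Z^n:\ d_1z^1_*[\zeta]+\dots+d_nz^n_*[\zeta]=0\text{ in }H_k(G^\delta;\Z)\Bigr\}.
\]
We claim that $\mathcal R$ is meager.

A point of $Z^n$ is a homomorphism from the free product $\Pi^{*n}$ to $G$. Let $\bar\zeta\in C_k(\Pi^{*n})$ be the sum of the $n$ copies of $\zeta$ with coefficients $d_1,\dots,d_n$. It is marked if we take the $\alpha_l$ from the first factor and count all other generators among the $\beta_\nu$.

A null-homology involves only finitely many elements of $G$ and finitely many relations between them. So each point of $\mathcal R$ factors as
\[
 \Pi^{*n}\to\pi\xrightarrow{\ \rho\ }G,
\]
where $\pi$ is finitely presented and $\bar\zeta$ becomes a boundary in $\pi$. There are countably many possibilities for $\Pi^{*n}\to\pi$. For each of them fix a finite symmetric generating set $S$ of $\pi$ containing the images of the generators. Recall that $G$ is an increasing union of countably many bounded sets $\cB$. Thus it suffices to show that the set $\mathcal R(\pi,\cB)$ of points admitting such a factorization with $\rho(S)\subseteq\cB$ is nowhere dense.

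Suppose that $\mathcal R(\pi,\cB)$ is dense in a non-empty open set $W\subseteq Z^n$. Choose $(z^1,\dots,z^n)\in W\cap Z_0^n$, and a cube $Q_0$ disjoint from the supports of the $g_l=z^1(\alpha_l)$. By Lemma~\ref{lem:family} we have $\|a_l-\id\|_{C^r}\le C\varepsilon$ for large $N$, with $C$ independent of $m$. By Lemma~\ref{lem:space} we can therefore fix $\varepsilon$ so small that
\[
 (z^1_\omega,z^2,\dots,z^n)\in W
\]
for all $m$, all $N\ge N_0(m)$ and all $\omega$. Approximate each of these points by a point of $\mathcal R(\pi,\cB)$, and let $\rho_\omega$ be the corresponding homomorphism on $\pi$. If the approximations are close enough, then (a), (b) and (c) of Proposition~\ref{prop:key} hold. This is impossible, so the claim is proved.

Taking $n=2$ and $(d_1,d_2)=(1,-1)$ shows that the diagonal of $Z^2$ is meager. So $Z$ has no isolated point. There are only countably many sets $\mathcal R$. By the Mycielski--Kuratowski Theorem \cite[19.1]{Kec95}, $Z$ contains a Cantor set such that no tuple of distinct points of it lies in any $\mathcal R$. This is the asserted linear independence. The dimension cannot exceed $\fc$, since $G$ has cardinality $\fc$.
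\end{proof}

Together with Lemma~\ref{lem:countable} this gives the following.

\begin{corollary}\label{cor:kernel}
The kernel of $H_{k_0}(BG^\delta;\Q)\to H_{k_0}(BG;\Q)$ has dimension $\fc$, and the same holds for $G_0$. Since $k_0\le q$, the Haefliger--Thurston conjecture fails on every manifold of dimension $q\ge2$, for every integer $r\ge2$.
\end{corollary}

\section{Examples and applications}\label{sect:applications}

We first translate the theorem into a statement on Haefliger's space. Then we return to locally continuous cohomology, and we end with a consequence for foliations.

\begin{corollary}\label{cor:haefliger}
The space $\BGam$ is not $(q+k_0)$-connected. If $r\ge1+q/2$ and $r\ne q+1$, then its first non-trivial homotopy group is $\pi_{q+2}(\BGam)$, and this group has rank $\fc$.
\end{corollary}

\begin{proof}
Take $M=\R^q$ and use Remark~\ref{rem:known}. If $\BGam$ were $(q+k_0)$-connected, then the reduced homology of $B\overline G$ would vanish up to degree $k_0$. By the Serre spectral sequence, $H_{k_0}(BG^\delta;\Q)\to H_{k_0}(BG;\Q)$ would be an isomorphism. This contradicts Corollary~\ref{cor:kernel}.

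Under the additional assumptions we have $k_0=2$, and $\Omega^q\BGam$ is simply connected. So $H_1(B\overline G;\Z)=0$ and $H_2(B\overline G;\Z)\cong\pi_{q+2}(\BGam)$. The kernel in Corollary~\ref{cor:kernel} is then a quotient of $H_2(B\overline G;\Q)$. The rank is at most $\fc$, because $B\overline G$ is modeled by a simplicial set with $\fc$ simplices.
\end{proof}

Thus, in this range, Mather's bound $q+1$ on the connectivity is optimal.

\begin{corollary}
Let $M$ be closed. The comparison map
\[
 \iota^{k_0}\colon H^{k_0}_{\mathrm{loc},c}(G_0,\Q)\to H^{k_0}(G_0^\delta,\Q)
\]
has a cokernel of cardinality $2^{\fc}$. If $r\ge1+q/2$, then $G_0$ has $2^{\fc}$ inequivalent central extensions by $\Q$ that cannot be described by a locally continuous cocycle.
\end{corollary}

\begin{proof}
The source has cardinality at most $\fc$, by Remark~\ref{rem:WW} and Lemma~\ref{lem:countable}. The target is dual to a vector space of dimension $\fc$. For $r\ge1+q/2$ we have $k_0=2$.
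\end{proof}

\begin{example}
Let $M$ be a surface. Then $k_0=2$, so $H_2(\Diff^r_c(M)^\delta;\Q)$ has dimension $\fc$ for every integer $r\ge2$. For $r=2$ we are in Case~I, and the classes are tori given by pairs of commuting $C^2$-diffeomorphisms supported in a disc. For $r=2$ in any dimension $q$, commuting $k$-tuples span a space of dimension $\fc$ in every degree $k\ge q$.
\end{example}

\begin{corollary}
Let $r\ge1+q/2$ and $r\ne q+1$. The torus $T^{q+2}$ carries $\fc$ oriented $C^r$-foliations by surfaces that are pairwise not cobordant, although their plane fields are all homotopic to a linear one.
\end{corollary}

\begin{proof}
Compose a map $T^{q+2}\to S^{q+2}$ of degree one with an element of $\pi_{q+2}(\BGam)$. This gives a Haefliger structure with trivial normal bundle. By Thurston's existence theorem in codimension at least two \cite{Thu74b}, it is homotopic to a $C^r$-foliation whose plane field is homotopic to a linear one.

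Let $B\Gamma^{r,+}_q$ be the classifying space for transversely oriented structures. The image of the fundamental class in $H_{q+2}(B\Gamma^{r,+}_q;\Z)$ is an invariant of oriented foliated cobordism. By the Serre exact sequence, the kernel of
\[
 \pi_{q+2}(\BGam)=H_{q+2}(\BGam;\Z)\to H_{q+2}(B\Gamma^{r,+}_q;\Z)
\]
is a quotient of the countable group $H_{q+3}(BSO_q;\Z)$. So the invariant takes $\fc$ values on our foliations, by Corollary~\ref{cor:haefliger}.
\end{proof}

No secondary characteristic class distinguishes these foliations, since $q+2<2q+1$.

\section{Supplements on differentiable functions}

We prove the two estimates that were used in the linearization. The first is a weak form of the entropy bound of Kolmogorov and Tikhomirov \cite{KT59}.

\begin{lemma}\label{lem:entropy}
For small $\eta>0$, a bounded subset of $G$ is covered by at most $\exp\bigl(C\eta^{-q/r}\log(1/\eta)\bigr)$ sets of $C^0$-diameter at most $\eta$.
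\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space, and cover the common support by finitely many coordinate cubes. In each cube take a grid of mesh $\eta^{1/r}$. At each grid point record all derivatives of order less than $r$, up to an error of $\eta$. This amounts to $O(\eta^{-q/r})$ entries, each with $O(1/\eta)$ possible values. By Taylor's formula, two maps with the same record are at distance $O(\eta)$. Replacing $\eta$ by a constant multiple of it gives the claim.
\end{proof}

The second estimate bounds the difference of two values of a function by its energy near the two points. For $2s\le q$ the proof splits a Riesz potential as in \cite{Hed72}, and the case $2s=q$ is a variant of the logarithmic inequality of \cite{BG80}.

Let $(v_m)$ be an admissible sequence in $C^s_c(\R^q)$. Recall that this means that $\|D^sv_m\|_{L^2}$ is bounded, and that so is $\|D^sv_m\|_{L^\infty}$ if $2s\le q$, or $\|v_m\|_{L^2}$ if $2s>q$. The \emph{local energy} at a sequence of points $z_m$ is
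\begin{equation}\label{eq:energy}
 E=\sup_{R>0}\ \limsup_{m\to\infty}\int_{B(z_m,R)}W_m,\qquad
 W_m=\begin{cases}|D^sv_m|^2&\text{if }2s\le q,\\|D^sv_m|^2+|v_m|^2&\text{if }2s>q.\end{cases}
\end{equation}

\begin{lemma}\label{lem:twopoint}
Suppose that $|z_m-z_m'|\le d$ for large $m$, and put $\Delta=\limsup_m|v_m(z_m)-v_m(z_m')|$. There is a constant $C$, depending only on $q$, $s$ and the bounds for $(v_m)$, such that
\begin{enumerate}
 \item $\Delta\le CE^{1/2}$ if $2s>q$;
 \item $\Delta\le CE^{s/q}$ if $2s<q$;
 \item $\Delta^2\le C\bigl(\varrho^{2s}+E\log(3d/\varrho)\bigr)$ for all $0<\varrho\le d$, if $2s=q$.
\end{enumerate}
Moreover, $\Delta=0$ if $|z_m-z_m'|\to0$ or if $\|D^sv_m\|_{L^2}\to0$.
\end{lemma}

\begin{proof}
Let $2s>q$. The first estimate is the Sobolev inequality on the unit balls around $z_m$ and $z_m'$. By the Sobolev embedding theorem the $v_m$ are uniformly H\"older continuous. We also have the Gagliardo--Nirenberg inequality
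\[
 \|v_m\|_{L^\infty}\le C\|v_m\|_{L^2}^{1-q/(2s)}\|D^sv_m\|_{L^2}^{q/(2s)}.
\]
These two facts give the last statement.

Let $2s\le q$. Taylor's formula along rays, averaged over all directions, gives
\[
 v(z)=\int\bigl\langle\mathcal K(z-x),D^sv(x)\bigr\rangle\,dx\qquad\text{for } v\in C^s_c(\R^q).
\]
Here the tensor-valued kernel $\mathcal K$ is smooth away from the origin and homogeneous of degree $s-q$. So $v_m(z_m)-v_m(z_m')$ is the integral of $D^sv_m$ against
\[
 J(x)=\mathcal K(z_m-x)-\mathcal K(z_m'-x).
\]
For $R\ge2|z_m-z_m'|$, the mean value theorem gives
\begin{equation}\label{eq:tail}
 \|J\|_{L^2(\R^q\setminus B(z_m,R))}\le C\,|z_m-z_m'|\,R^{s-1-q/2}.
\end{equation}

Let $U$ be the union of the balls of radius $\varrho$ around $z_m$ and $z_m'$. Then $\|J\|_{L^1(U)}\le C\varrho^s$. If $2s<q$, then the integral of $|J|^2$ over the complement of $U$ is at most $C\varrho^{2s-q}$. If $2s=q$ and $\varrho\le d$, it is at most $C\log(3d/\varrho)$. To see this, estimate the two kernels separately on $B(z_m,2d)$, and use \eqref{eq:tail} outside this ball.

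Now use the $L^\infty$-bound for $D^sv_m$ on $U$. Use the Cauchy--Schwarz inequality on $B(z_m,R)\setminus U$ and, separately, on the complement of $B(z_m,R)$. Let $m\to\infty$ and then $R\to\infty$. By \eqref{eq:tail} the outer part disappears. For $2s=q$ this gives the third estimate. For $2s<q$ it gives
\[
 \Delta\le C\bigl(\varrho^s+\varrho^{s-q/2}E^{1/2}\bigr)\qquad\text{for all }\varrho>0,
\]
and the second estimate follows by letting $\varrho$ tend to $E^{1/q}$.

If $\|D^sv_m\|_{L^2}\to0$, then $E=0$, and letting $\varrho\to0$ gives $\Delta=0$. If $|z_m-z_m'|\to0$, then \eqref{eq:tail} with $R=\varrho$ gives $\Delta\le C\varrho^s$ for every $\varrho>0$. So again $\Delta=0$.
\end{proof}

\end{document}
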